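\documentclass[12pt,reqno]{amsart}

\usepackage{amsthm,amsmath,amsfonts,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\uR}{\underline{R}}
\newcommand{\uZ}{\underline{Z}}
\newcommand{\TF}{\mathrm{TF}}
\newcommand{\sea}{\mathrm{s}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\numberwithin{equation}{section}

\begin{document}

\title[Potential energy surfaces for Coulomb molecules]{Born-Oppenheimer potential energy surfaces for Schr\"odinger, Hartree-Fock and Kohn-Sham models}
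\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Born-Oppenheimer potential energy surface of a neutral molecule differs from its Thomas-Fermi counterpart by $O(R^{-7+\epsilon})$ as the smallest internuclear distance $R$ tends to zero, uniformly in all nuclear charges. The result holds for the many-body Schr\"odinger operator, for Hartree-Fock theory, and for Kohn-Sham models in the local density approximation. This proves a conjecture of Solovej. As a consequence, binding energies are bounded above and equilibrium bond lengths are bounded below, independently of the charges.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ nuclei with positive charges $\uZ=(z_1,\dots,z_K)$ be fixed at distinct points $\uR=(R_1,\dots,R_K)$ of $\R^3$. We put $Z=\sum_jz_j$, $z_{\min}=\min_j z_j$ and
\[
V(x)=\sum_{j=1}^K\frac{z_j}{|x-R_j|},\qquad U=\sum_{i<j}\frac{z_iz_j}{|R_i-R_j|},\qquad R=\min_{i\ne j}|R_i-R_j|.
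\]
The electrons have two spin states and kinetic energy $T=-\Delta/2$. We write $w(x)=|x|^{-1}$, $D(f_1,f_2)=\frac12\int f_1\,(w\star f_2)$ and $D(f)=D(f,f)$. Let $\mathcal{DM}$ be the set of operators $0\le\gamma\le1$ on $\mathfrak h=L^2(\R^3;\mathbb C^2)$ with $\tr(1+T)\gamma<\infty$. We consider three definitions of the electronic energy $E_V(n)$.

\begin{itemize}
\item[(Q)] In Schr\"odinger theory, $E_V(n)$ is the infimum, over integers $0\le N\le n$, of the spectrum of
\[
H=\sum_{i=1}^N\bigl(T_i-V(x_i)\bigr)+\sum_{i<j}|x_i-x_j|^{-1}\quad\text{on }\textstyle\bigwedge^N\mathfrak h .
\]
\item[(HF)] In Hartree-Fock theory, it is the infimum, over $\gamma\in\mathcal{DM}$ with $\tr\gamma\le n$, of
\[
\tr(T-V)\gamma+D(\rho_\gamma)-\frac12\iint\frac{|\gamma(x,y)|^2}{|x-y|}\,dx\,dy .
\]
\item[(KS)] In Kohn-Sham theory with the local density approximation, it is the infimum over the same set of $\tr(T-V)\gamma+D(\rho_\gamma)-\int g(\rho_\gamma)$, where $g\in C^1([0,\infty))$ and
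\begin{equation}\label{eq.g}
g(0)=0,\qquad 0\le g'(s)\le C(1+s^\beta)\quad\text{for some }0<\beta<2/3 .
\end{equation}
\end{itemize}
Surplus electrons can be sent to infinity, so one may equally well fix the particle number to be $n$, or $\lfloor n\rfloor$ in (Q). Model (Q) is also Kohn-Sham theory with the exact exchange-correlation functional.

The neutral Thomas-Fermi (TF) energy is
\[
E_V^\TF=\inf_{\rho\ge0}\Bigl\{\frac3{10}(3\pi^2)^{2/3}\int\rho^{5/3}-\int V\rho+D(\rho)\Bigr\}.
\]
With $V_j(x)=z_j|x-R_j|^{-1}$, the potential energy surfaces are
\[
D(\uZ,\uR)=E_V(Z)+U-\sum_jE_{V_j}(z_j),\qquad
D^\TF(\uZ,\uR)=E_V^\TF+U-\sum_jE_{V_j}^\TF .
\]

The function $D^\TF$ is nonnegative and nondecreasing in each $z_j$ \cite{LiebSimon,LiebTF}. By a theorem of Brezis and Lieb \cite{BrezisLieb}, it has a finite limit $\Gamma(\uR)>0$ as $z_{\min}\to\infty$, which is homogeneous of degree $-7$. Solovej \cite{SolovejTF} conjectured that this universal curve also describes the Schr\"odinger energy: for homonuclear diatomic molecules, the upper and lower limits of $D(\uZ,\uR)$ as $Z\to\infty$ should both be $\Gamma(\uR)+o(R^{-7})$ as $R\to0$. He called this the generalized ionization conjecture for molecules, and noted that it was open in Hartree-Fock theory as well.

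Samojlow \cite{Samojlow} proved the analogous statement for diatomic molecules in reduced Hartree-Fock theory ($g=0$). Goto \cite{Goto} obtained $|D-D^\TF|\le CR^{-7+\epsilon}$, for some $\epsilon>0$ and any $K$, in model (KS). Her theorem assumes $\beta\le2/5$ and comparable charges, $z_{\min}\ge\max\{1,\delta_0\max_jz_j\}$, and she explains why the proof does not cover Hartree-Fock exchange. For model (Q), recent preprints of OpenAI \cite{OAI1,OAI2,OAI3} establish the uniform bound on the excess charge of molecules and the atomic parts of Solovej's conjecture, which concern ionization energies and radii. Their theorems do not address $D(\uZ,\uR)$, and we know of no proof of the molecular part in (Q) or (HF).

We prove it in all three models, with no condition on the charges. Set $\beta=1/3$ in (Q) and (HF), and let
\[
\theta=\min\Bigl\{\frac{11}{10},\frac74(2-3\beta)\Bigr\},\qquad
\epsilon=\frac{\theta}{8-\theta},\qquad \epsilon'=\frac{8\theta}{15-\theta}.
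\]
Thus $\epsilon=11/69$ and $\epsilon'=88/139$ in (Q), in (HF), and in (KS) with $\beta\le2/5$.

\begin{theorem}\label{thm.main}
In each of the models \textup{(Q)}, \textup{(HF)}, \textup{(KS)} there is a constant $C$, depending only on $K$ and, in \textup{(KS)}, on $g$, such that for all $z_1,\dots,z_K>0$ and all $\uR$
\begin{equation}\label{eq.main}
\bigl|D(\uZ,\uR)-D^\TF(\uZ,\uR)\bigr|\le C\min\{1,R\}^{-7+\epsilon}.
\end{equation}
Furthermore, for $R\le1$,
\begin{equation}\label{eq.limit}
\limsup_{z_{\min}\to\infty}\bigl|D(\uZ,\uR)-\Gamma(\uR)\bigr|\le CR^{-7+\epsilon'}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor.main}
In each model there are $c,C>0$, depending only on $K$ and $g$, such that
\[
D(\uZ,\uR)\ge cR^{-1}-C\qquad\text{whenever }z_{\min}\ge1 .
\]
Hence the binding energy is at most $C$. Every configuration with $D(\uZ,\uR)\le0$, and in particular every minimizing configuration, satisfies $R\ge c/C$.
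\end{corollary}

In (KS), under the assumptions recalled above, the bound on $R$ is due to Goto \cite{Goto}. In (Q), the earlier lower bounds on bond lengths that we know of tend to zero as $Z\to\infty$; see \cite{RuskaiSolovej,Ivrii}.

\begin{remark}
The range $\beta<2/3$ is the one suggested in \cite{Goto}. At $\beta=2/3$ the exchange-correlation term has the same order as the TF kinetic energy.
\end{remark}

\begin{remark}
We do not claim that $\epsilon$ or $\epsilon'$ is optimal; formally, the first correction to $\Gamma(\uR)$ in (Q) has order $R^{-5}$. We also do not prove that $D(\uZ,\uR)$ converges as $z_{\min}\to\infty$, and we obtain no upper bound on bond lengths.
\end{remark}

As in \cite{Samojlow,Goto}, we follow Solovej's idea \cite{SolovejRHF,SolovejHF} of propagating a comparison with TF theory outwards from the scale $z^{-1/3}$. As in \cite{OAI1,OAI2}, we measure energies from a minimum over all particle numbers, with a price per electron, and we replace the outer electrons of a correlated state by a Fermi sea. Those papers control correlations by conditioning on noisy observations. We minimize a penalized energy instead, and read off a covariance bound from the second variation. No result of \cite{Samojlow,Goto,OAI1,OAI2,OAI3} is used below.

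For molecules there is a further difficulty. The inner shells of different atoms are correlated, and their van der Waals attraction has to be bounded independently of the number of shells. We deduce such a bound from an atomic screening estimate which holds for \emph{all} states and has error $t^{-7+\theta}$ at scale $t$. The sum over shells converges when $\theta>1$. We therefore need semiclassics beyond the order of the Scott correction, which we take from Solovej and Spitzer \cite{SolovejSpitzer}.

Section~\ref{sec.states} contains the initial estimate, the replacement of outer electrons and the covariance bound. Section~\ref{sec.screened} proves the screening estimate for atoms. Section~\ref{sec.proof} treats the interaction between atomic cores and proves Theorem~\ref{thm.main} and Corollary~\ref{cor.main}.

\section*{Conventions}

We allow $K=1$, with $R=\infty$. Constants $c,C>0$ may depend on $K$, on $g$ and on the auxiliary parameter $\Lambda$ below. They never depend on the charges, the positions, the state or the length scale. We set
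\[
d(x)=\min_j|x-R_j|,\qquad A_t=\{d>t\},\qquad e(t)=t^{-7+\theta},\qquad\kappa=\theta/20 .
\]

Let $\rho^\TF$ be the TF minimizer, $\phi=V-w\star\rho^\TF$, and $p(s)=(2s)_+^{5/2}/(15\pi^2)$. An index $j$ marks the corresponding object for the single nucleus $(z_j,R_j)$. We use the following facts from \cite{LiebSimon,LiebTF}:
\begin{gather}
\rho^\TF=p'(\phi),\qquad\int\rho^\TF=Z,\qquad E_V^\TF=-\int p(\phi)-D(\rho^\TF),\label{eq.TF1}\\
\phi_j\le\phi\le\sum_i\phi_i,\qquad
c\le\frac{\phi_j(x)}{\min\{V_j(x),|x-R_j|^{-4}\}}\le C,\label{eq.TF2}\\
4\pi|x-R_j|^2p''(\phi_j(x))\to18\quad\text{as }z_j^{1/3}|x-R_j|\to\infty.\label{eq.TF3}
\end{gather}
The last line is the Sommerfeld asymptotics. Interior Schauder estimates for $\Delta\phi=4\pi p'(\phi)$ give $|\partial^\alpha\phi|\le Cd^{-4-|\alpha|}$ for $|\alpha|\le3$.

In (Q), a \emph{state} $\omega$ is a countable mixture of antisymmetric wave functions with arbitrary particle numbers. Its mean particle number, kinetic energy and repulsion are required to be finite. It has a density matrix $\gamma\in\mathcal{DM}$, a density $\rho$ and a pair density $\rho^{(2)}\ge0$. We write $\hat\rho=\sum_i\delta_{x_i}$, so that $\langle\hat\rho\rangle_\omega=\rho$. In (HF) and (KS), a state is an element $\gamma$ of $\mathcal{DM}$. In (HF) we identify it with the associated quasi-free state, for which $\rho^{(2)}(x,y)=\rho(x)\rho(y)-|\gamma(x,y)|^2$.

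The energy is $\E(\omega)=\tr(T-V)\gamma+I(\omega)$, where $I(\omega)=\frac12\iint\rho^{(2)}(x,y)|x-y|^{-1}$ in (Q) and (HF), and $I(\omega)=D(\rho)-\int g(\rho)$ in (KS). We put
\[
\F(\omega)=\E(\omega)+\mu\Bigl(\int\rho-Z\Bigr),\qquad F=\inf_\omega\F(\omega)\le E_V(Z)\le0 .
\]
Here $\mu$ is a large constant depending only on $g$. It is fixed in the proofs of Lemmas~\ref{lem.initial} and~\ref{lem.replace}.

Fix a radial probability density $\sigma\in C_c^\infty(B(0,1))$. We smear charges by
\[
Sf=\int\sigma_x\,f(dx),\qquad\sigma_x(y)=\frac1{\ell(x)^3}\,\sigma\Bigl(\frac{y-x}{\ell(x)}\Bigr),\qquad\ell=\frac{\min\{d^{5/3},d\}}{20}.
\]
Note that $|\nabla\ell|\le1/12$. The distance of a state from TF theory is measured by
\[
P_t(\omega)=\|\rho-\rho^\TF\|_t^2,\qquad\|f\|_t^2=\int_{A_t}|\nabla(w\star Sf)|^2 .
\]
Thus $P_t(\omega)=\int_{A_t}|\nabla u_\omega|^2$, where $u_\omega=w\star f_\omega$ and $f_\omega=S(\rho-\rho^\TF)$. Up to sign and smearing, $u_\omega$ is the difference between the screened potentials of $\omega$ and of TF theory. Our standard error term is
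\[
\cR=\cR_t(\omega)=e(t)+t^\kappa P_t(\omega).
\]

\section{Properties of low-energy states}\label{sec.states}

In this section $0<t\le\min\{1,R\}/10$. A function on $A_t$ can be extended into the balls $B(R_j,t)$ with comparable Dirichlet integral. Hence the Hardy and Sobolev inequalities give, for $u$ vanishing at infinity,
\begin{equation}\label{eq.hardy}
\int_{A_t}\frac{u^2}{d^2}+\|u\|_{L^6(A_t)}^2\le C\int_{A_t}|\nabla u|^2,\qquad D(f)\le C\int d^2f^2 .
\end{equation}
Suppose that $-\Delta u=4\pi f$ and that $m$ is a Lipschitz function vanishing outside $A_t$. Since $4\pi mf=-\operatorname{div}(m\nabla u)+\nabla m\cdot\nabla u$, we have
\begin{equation}\label{eq.mult}
(8\pi D(mf))^{1/2}\le\|m\nabla u\|_{L^2}+C\|d\,\nabla m\|_{L^\infty}\|\nabla u\|_{L^2(A_t)}.
\end{equation}
The adjoint of $S$ is $S^*\zeta(x)=\int\sigma(y)\zeta(x+\ell(x)y)\,dy$. The maps $x\mapsto x+\ell(x)y$, $|y|\le1$, are uniformly bi-Lipschitz, so $\|\nabla S^*\zeta\|_{L^2}+\|(S^*\zeta-\zeta)/\ell\|_{L^2}\le C\|\nabla\zeta\|_{L^2}$. By duality,
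\begin{equation}\label{eq.smear}
D(Sf)\le CD(f),\qquad D(Sf-f)\le C\int\ell^2f^2 .
\end{equation}

\begin{lemma}\label{lem.basic}
Every state satisfies the following bounds.
\begin{itemize}
\item[(a)] $\int_{A_{3t}}\rho/d\le C(t^{-4}+(P_t/t)^{1/2})\le Ct^3(t^{-7}+P_t)$.
\item[(b)] If $m=0$ outside $A_{4t}$ and $|\nabla m|\le\Lambda t/d^2$, then
\[
D\bigl(S(m(\rho-\rho^\TF))-mf_\omega\bigr)\le Ct^{4/3}(t^{-7}+P_t).
\]
\item[(c)] Let $K=1$. If $\zeta\in C^1_c(B(R_1,\Lambda t))$ is harmonic in $B(R_1,4t)$ and $|\Delta\zeta|\le t^{-2}$, then $|\int\zeta(\rho-\rho^\TF)|^2\le Ct(P_t+e(t))$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\zeta=\min\{t/d,(d/t-1)_+\}$. Then $\int|\nabla\zeta|^2\le Ct$, so $\int\zeta f_\omega\le C(tP_t)^{1/2}$. It remains to note that $S\rho^\TF\le Cd^{-6}$ and that $S^*\zeta\ge ct/d$ on $A_{3t}$.

(b) Let $\zeta=\min\{1,(d/t-1)_+\}$. Since $\ell t/d^2\le t^{2/3}$ on $A_t$, the charge in question is bounded in absolute value by
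\[
Ct^{2/3}\zeta\,S(\rho+\rho^\TF)=Ct^{2/3}\zeta\,(f_\omega+2S\rho^\TF).
\]
The claim follows from the positivity of $w$, \eqref{eq.hardy} and \eqref{eq.mult}.

(c) By \eqref{eq.hardy}, $4\pi|\int\zeta f_\omega|=|\int u_\omega\Delta\zeta|\le C(tP_t)^{1/2}$. By the mean value formula, $\zeta-S^*\zeta$ is supported in $\{3t<d<2\Lambda t\}$ and is bounded by $C\ell^2t^{-2}\le Ct^{4/3}$. Its integral against $\rho-\rho^\TF$ is controlled by (a).
\end{proof}

We take the following results from \cite{SolovejSpitzer}, restated in our units and with spin. Part (a) is Theorem~12 together with Lemma~14 of that paper. Part (b) is contained in its Theorem~16, after TF scaling. We write $\tr[\,\cdot\,]_-\le0$ for the sum of the negative eigenvalues.

\begin{theorem}[Solovej-Spitzer]\label{thm.SS}
\textup{(a)} Let $B$ be a unit ball, let $\zeta\in C_c^7(B)$ and $W\in C^3(\overline B)$ be real, and let $0<\hbar\le4$. Then
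\[
\tr(\hbar^2T-W)\zeta\gamma\zeta+\hbar^{-3}\int\zeta^2p(W)\ge-C\hbar^{-3+6/5}\quad\text{for all }\gamma\in\mathcal{DM}.
\]
There is an operator $0\le\gamma\le1$ for which the left side has modulus at most $C\hbar^{-3+6/5}$ and $|\rho_\gamma-\hbar^{-3}p'(W)|\le C\hbar^{-3+9/10}$ a.e.\ in $B$. The constants depend only on bounds for $\|\zeta\|_{C^7}$ and $\|W\|_{C^3}$.

\textup{(b)} For an atom of charge $z\ge1$ there is $\gamma\in\mathcal{DM}$ with $\tr\gamma\le Cz$ and
\[
\tr(T-\phi)\gamma+D(\rho_\gamma-\rho^\TF)\le\tr[T-\phi]_-+Cz^{2-1/30}.
\]
\end{theorem}

\begin{lemma}[Initial step]\label{lem.initial}
Let $K=1$ and $\bar z=\max\{z_1,1\}$. Then $F\ge-C\bar z^{7/3}$, and every state satisfies
\[
\tfrac14D(\rho-\rho^\TF)\le\F(\omega)-F+C\bar z^{(7-\theta)/3}.
\]
\end{lemma}

\begin{proof}
Let $E_0=\tr[T-\phi]_--D(\rho^\TF)$. The Lieb-Thirring inequality \cite{LiebThirring} gives $E_0\ge-C\bar z^{7/3}$. We have $F\le E_0+C\bar z^{(7-\theta)/3}$. For $z_1<1$ this follows from $F\le0$. For $z_1\ge1$ we use the density matrix of Theorem~\ref{thm.SS}(b), or its quasi-free state, for which $I\le D(\rho)$.

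It remains to prove
\begin{equation}\label{eq.init}
\F(\omega)\ge E_0+\tfrac14D(\rho-\rho^\TF)-C\bar z^{(7-\theta)/3}.
\end{equation}
In (Q) and (HF) we may assume, by convexity, that $\omega$ is a single wave function. The Lieb-Oxford inequality \cite{LiebOxford}, or \eqref{eq.g}, gives $I(\omega)\ge D(\rho)-C\int(\rho+\rho^{1+\beta})$. Put $a=\tr(T-\phi)\gamma-\tr[T-\phi]_-\ge0$ and $b=D(\rho-\rho^\TF)$. Then
\[
\F(\omega)\ge E_0+a+b-C\int\rho^{1+\beta}+(\mu-C)\int\rho-\mu z_1 .
\]
Use the IMS formula with cutoffs varying in $\{1<d<2\}$. The inner part of $\tr(T-\phi)\gamma$ is at least $\tr[T-\phi]_-$, and $\phi\le C$ in the outer part. So $\int_{d>2}\rho^{5/3}\le C(a+\int\rho)$ by the Lieb-Thirring inequality, and hence $C\int_{d>2}\rho^{1+\beta}\le a/2+C'\int\rho$. We take $\mu\ge C+C'$.

With $Y=a+b+\bar z^{7/3}$ we also have $\int\rho^{5/3}\le CY$ and $\int_{d\le2}\rho\le z_1+Cb^{1/2}\le CY^{1/2}$. By H\"older's inequality,
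\[
C\int_{d\le2}\rho^{1+\beta}\le CY^{1-(2-3\beta)/4}\le\tfrac14(a+b)+C\bar z^{(7-\theta)/3}.
\]
This proves \eqref{eq.init}.
\end{proof}

For any $K$, the potential $V$ is a convex combination of the potentials $Z/|x-R_j|$. Therefore
\begin{equation}\label{eq.crude}
F\ge-C\max\{Z,1\}^{7/3}.
\end{equation}

A \emph{cutoff at scale $t$} is a pair of smooth functions $\chi,\eta\ge0$ such that $\chi^2+\eta^2=1$, $\eta=0$ outside $A_{4t}$, and
\[
|\partial^\alpha\chi|+|\partial^\alpha\eta|\le\Lambda t\,d^{-1-|\alpha|}\qquad(1\le|\alpha|\le7).
\]
For the rest of this section we fix such a pair, and a real function $v$ with
\begin{equation}\label{eq.v}
|\partial^\alpha v|\le d^{-4-|\alpha|}\qquad(|\alpha|\le3).
\end{equation}
We now construct a Fermi sea for the potential $\phi+v$. It is truncated at the distance
\[
\tau=t^{1-3\kappa},\qquad\text{for which}\quad\tau^{-7}=t^\kappa e(t).
\]

\begin{lemma}[Fermi sea]\label{lem.sea}
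There is a universal $c_0>0$ such that for all $\gamma\in\mathcal{DM}$
\begin{multline}\label{eq.sealow}
\tr(T-\phi-v)\eta\gamma\eta+\int\eta^2p(\phi+v)\\
\ge c_0\int\eta^2\min\{d,1\}^\theta\rho_\gamma^{5/3}-Ce(t)-C\int_{A_{4t}}\frac{\rho_\gamma}{d^2}.
\end{multline}
Moreover, there is a trace class operator $0\le\gamma'\le1$ such that $\gamma^\sea=\eta\gamma'\eta$ satisfies
\begin{equation}\label{eq.seaup}
\Bigl|\tr(T-\phi-v)\gamma^\sea+\int\eta^2p(\phi+v)\Bigr|\le Ce(t).
\end{equation}
Its density $\rho^\sea$ vanishes on $A_{2\tau}$. The function $\xi=\rho^\sea-\eta^2p'(\phi+v)$ vanishes outside $A_{4t}$, and
\begin{equation}\label{eq.xi}
\xi\le Cd^{-51/10},\qquad|\xi|\le C\min\{d^{-6},\tau^{-5}d^{-1}\}.
\end{equation}
In particular $D(\xi)\le C\tau^{-7}$ and $|w\star\xi|\le C\tau^{-4}$.
\end{lemma}

\begin{proof}
Take a Whitney partition $\sum_k\vartheta_k^2=1$ of $\{d>0\}$. Here $\vartheta_k\in C_c^\infty(B(x_k,d_k/4))$ with $d_k=d(x_k)$, the balls have bounded overlap, and $|\partial^\alpha\vartheta_k|\le C_\alpha d_k^{-|\alpha|}$. Each dyadic range of $d_k$ contains at most $C$ indices. We keep only those $k$ for which $\eta_k=\eta\vartheta_k$ is not zero.

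The substitution $x=x_k+d_ky/4$ turns $T-\phi-v$ into $d_k^{-4}(\hbar^2T-W)$, with $\hbar=4d_k$ and $\|W\|_{C^3}\le C$. So for $d_k\le1$, Theorem~\ref{thm.SS}(a) applies to $\eta_k$. It has energy error $Cd_k^{-7+6/5}$, and it provides an operator $\gamma_k$ with density error $Cd_k^{-51/10}$. Set $\gamma'=\sum_{d_k\le\tau}\vartheta_k\gamma_k\vartheta_k$. The omitted balls lie in $A_{\tau/2}$, so \eqref{eq.seaup} follows by summation. The bounds \eqref{eq.xi} follow because $\tau^5\le t^{41/10}$.

For the lower bound we use a weighted Lieb-Thirring inequality: for bounded Lipschitz $\zeta\ge0$,
\begin{equation}\label{eq.wLT}
c\int\zeta^2\rho_\gamma^{5/3}\le\tr T\zeta\gamma\zeta+\int|\nabla\zeta|^2\rho_\gamma .
\end{equation}
To prove it, let $\mathsf k$ be the kinetic energy density of $\gamma$ and let $\zeta_s=\min\{1,(\zeta/s-1)_+\}$. The usual inequality gives $c\int\zeta_s^{10/3}\rho_\gamma^{5/3}\le\int(\zeta_s^2\mathsf k+|\nabla\zeta_s|^2\rho_\gamma)$. Integration against $s\,ds$ yields $c\int\zeta^2\rho_\gamma^{5/3}\le\int(\zeta^2\mathsf k+|\nabla\zeta|^2\rho_\gamma)$, which implies \eqref{eq.wLT}.

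Now localize with the $\vartheta_k$ by the IMS formula. In the $k$-th term, apply \eqref{eq.wLT} to the fraction $\frac12\min\{d_k,1\}^\theta$ of the kinetic energy. If $d_k\le1$, apply Theorem~\ref{thm.SS}(a) to what remains; the missing fraction changes the Weyl term by $O(d_k^{-7+\theta})$. If $d_k>1$, use $\phi+v\le Cd^{-2}$. Summation gives \eqref{eq.sealow}.
\end{proof}

Let $\omega_\chi$ be the localized state. Its density matrix is $\chi\gamma\chi$ and, in (Q) and (HF), its pair density is $\chi^2(x)\chi^2(y)\rho^{(2)}(x,y)$; see \cite{Lewin}. Define
\[
\G(\omega)=\F(\omega_\chi)+\tr(T-V+\mu)\gamma^\sea+2D(\chi^2\rho,\rho^\sea)+D(\rho^\sea).
\]
The Fock space construction of \cite{Lewin} allows us to attach the sea to $\omega_\chi$, although their supports overlap.

\begin{lemma}[Gluing]\label{lem.glue}
For every state $\omega$ there is a state $\omega^\sharp$ with density $\rho^\sharp=\chi^2\rho+\rho^\sea$ and $\F(\omega^\sharp)\le\G(\omega)$. In \textup{(Q)}, its particle number has variance at most
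$\Var_\omega\bigl(\sum_i\chi^2(x_i)\bigr)+\int\chi^2\eta^2\rho+\int\rho^\sea$.
\end{lemma}

\begin{proof}
In (KS), take $\chi\gamma\chi+\gamma^\sea\le\chi^2+\eta^2=1$ and use that $g$ is nondecreasing.

In the other models, let $\omega'$ be the quasi-free state of $\gamma'$, and regard $\omega\otimes\omega'$ as a state on the Fock space over $\mathfrak h\oplus\mathfrak h$. Apply the second quantization of the unitary $\bigl(\begin{smallmatrix}\chi&\eta\\-\eta&\chi\end{smallmatrix}\bigr)$ and trace out the second factor. The resulting state $\omega^\sharp$ commutes with the particle number, and it is quasi-free if $\omega$ is. Its correlation functions are those of the field $\chi a+\eta a'$, where $a$ and $a'$ are the annihilation operators of the two factors. Hence its density matrix is $\chi\gamma\chi+\gamma^\sea$, and its pair density is
\begin{multline*}
\chi^2(x)\chi^2(y)\rho^{(2)}(x,y)+(\chi^2\rho)(x)\rho^\sea(y)+\rho^\sea(x)(\chi^2\rho)(y)+\rho^\sea(x)\rho^\sea(y)\\
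-|\gamma^\sea(x,y)|^2-2\operatorname{Re}\tr_{\mathbb C^2}\bigl[(\chi\gamma\chi)(x,y)\gamma^\sea(y,x)\bigr].
\end{multline*}
The second line has nonpositive integral against a positive definite kernel. The kernels $|x-y|^{-1}$ and $1$ give the two assertions.
\end{proof}

Write $D_S(f_1,f_2)=D(Sf_1,Sf_2)$. For a wave function $\omega$ in (Q), put
\[
X(\omega)=\bigl\langle D_S\bigl((1+\chi^2)(\hat\rho-\rho),\ \eta^2(\hat\rho-\rho)\bigr)\bigr\rangle_\omega .
\]
In (HF) and (KS), put $X=0$. Whenever $X$ occurs in (Q), the state is understood to be a single wave function. The next lemma estimates the energy gained in passing from $\omega$ to $\omega^\sharp$.

\begin{lemma}[Replacement]\label{lem.replace}
Assume that $\int_{A_t}|\nabla v|^2\le\Lambda P_t(\omega)$. Let $m=\eta^2$ and $q=p'(\phi+v)-p'(\phi)$. Then
\[
\F(\omega)-\G(\omega)\ge\int m(u_\omega+v)(f_\omega-q)-D\bigl(m(f_\omega-q)\bigr)-|X(\omega)|-C\cR .
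\]
\end{lemma}

\begin{proof}
On $A_t$, each of the functions $d^{-2}$, $\ell^{-1}$, $\ell^2d^{-6}$ and $d^{-4+\theta}$ is at most $Ct^{-3+\theta}/d$. So Lemma~\ref{lem.basic}(a) gives
\begin{equation}\label{eq.errors}
\int_{A_{3t}}\bigl(d^{-2}+\ell^{-1}+\ell^2d^{-6}+d^{-4+\theta}\bigr)(\rho+d^{-6})\le C\cR .
\end{equation}

We smear the repulsion in the manner of Onsager \cite{Onsager}. By Newton's theorem, the kernel $w_S(x,y)=2D(\sigma_x,\sigma_y)$ satisfies $0\le w_S\le\min\{|x-y|^{-1},C/\ell(x)\}$. It equals $|x-y|^{-1}$ when $|x-y|\ge\ell(x)+\ell(y)$. In $I(\omega)-I(\omega_\chi)$ the Coulomb kernel is multiplied by $1-\chi^2(x)\chi^2(y)\ge0$, so we may lower it to $w_S$. This gives
\begin{equation}\label{eq.I}
I(\omega)-I(\omega_\chi)\ge D_S(\rho)-D_S(\chi^2\rho)+X-J,
\end{equation}
where $J$ depends on the model.

In (Q), $J=\frac12\int(1-\chi^4)w_S(x,x)\rho$ is the self-energy. In (HF), we may take $J=\iint m(x)w_S(x,y)|\gamma(x,y)|^2$, and $\int|\gamma(x,y)|^2dy\le\rho(x)$. In both cases $J\le C\int m\rho/\ell\le C\cR$. In (KS),
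\begin{align*}
J=\int\bigl(g(\rho)-g(\chi^2\rho)\bigr)&\le C\int m(\rho+\rho^{1+\beta})\\
&\le c_0\int m\min\{d,1\}^\theta\rho^{5/3}+C_g\int m(1+d^{-4+\theta})\rho,
\end{align*}
by Young's inequality and $\theta\le4-6\beta$. The constant $C_g$ depends only on $g$, and we take $\mu\ge C_g$.

Let $\nu=m\rho-\rho^\sea$. We combine the IMS formula, the identity $V=(\phi+v)-v+w\star\rho^\TF$, Lemma~\ref{lem.sea}, \eqref{eq.errors} and \eqref{eq.I}. The result is
\begin{multline*}
\F(\omega)-\G(\omega)\ge\int v\nu+D_S(\rho)-D_S(\chi^2\rho)\\
-2D(\rho^\TF,\nu)-2D(\chi^2\rho,\rho^\sea)-D(\rho^\sea)-|X|-C\cR .
\end{multline*}
We may replace $D$ by $D_S$ in the second line, and $\int v\nu$ by $\int vS\nu$. Indeed, $\nu$ and $\rho^\sea$ vanish outside $A_{4t}$, $\rho^\TF+\rho^\sea\le Cd^{-6}$, and $|v-S^*v|\le C\ell^2d^{-6}$. So the cost is at most $C\int_{A_{3t}}\ell^2d^{-6}(\rho+d^{-6})\le C\cR$. Since $\chi^2\rho+\rho^\sea=\rho-\nu$, we arrive at
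\[
\F(\omega)-\G(\omega)\ge\int(u_\omega+v)S\nu-D(S\nu)-|X|-C\cR .
\]

Finally, $\nu=m(\rho-\rho^\TF)-mq-\xi$ and $|q|\le Cd^{-2}|v|\le Cd^{-6}$. By Lemma~\ref{lem.basic}(b), \eqref{eq.smear} and Lemma~\ref{lem.sea}, we have $S\nu=m(f_\omega-q)+\nu'$, where $\nu'$ vanishes outside $A_{3t}$ and
\[
D(\nu')\le Ct^{4/3}(t^{-7}+P_t)+C\tau^{-7}\le Ct^\kappa\cR .
\]
By \eqref{eq.hardy} and \eqref{eq.mult}, $D(m(f_\omega-q))\le CP_t$. Omitting $\nu'$ therefore costs at most $C(P_tD(\nu'))^{1/2}+D(\nu')\le C\cR$.
\end{proof}

The covariance $X$ need not be small in a given state. However, we can always pass to a state in which it is small.

\begin{lemma}[Covariance bound]\label{lem.select}
Let $t'\ge t$ and $\lambda\ge0$. For every state $\omega_0$ there is a state $\omega$ with $|X(\omega)|\le C\cR_t(\omega)$ and
\[
\F(\omega)-\lambda P_{t'}(\omega)\le\F(\omega_0)-\lambda P_{t'}(\omega_0)+C\cR_t(\omega).
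\]
The constant does not depend on $t'$ or $\lambda$, and $\omega$ does not depend on $v$.
\end{lemma}

\begin{proof}
Only (Q) requires an argument. The functional $\F-\lambda P_{t'}$ is concave, so we may assume that $\omega_0$ is an $N$-particle wave function. At a cost of at most $1$, we may also assume that it lies in $H_0^1(B^N)$ for a large ball $B$. Put
\[
P'(\omega)=\|(1+\chi^2)(\rho-\rho^\TF)\|_t^2 .
\]
Since $1+\chi^2=2-\eta^2$, Lemma~\ref{lem.basic}(b) and \eqref{eq.mult} give $tP'\le C\cR$.

The seminorms $\|\cdot\|_t$ and $\|\cdot\|_{t'}$ are continuous on $L^1$. By compactness, $\F-\lambda P_{t'}-tP'$ has a minimizer $\psi$ among the normalized antisymmetric functions in $H_0^1(B^N)$. We take $\omega=\psi$. The energy inequality is then clear, and it remains to bound $X$.

Let $\rho$ be the density of $\psi$, and expand the quadratic functionals $P_{t'}$ and $P'$ around $\rho$. We find a bounded function $Y$ such that, with $H_Y=H-\sum_iY(x_i)$, every competitor $\psi'$ satisfies
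\begin{equation}\label{eq.second}
\langle H_Y\rangle_{\psi'}-\langle H_Y\rangle_\psi\ge t\|(1+\chi^2)(\rho_{\psi'}-\rho)\|_t^2 .
\end{equation}
In particular $\psi$ is a Dirichlet ground state of $H_Y$.

Let $\zeta$ be real, bounded and Lipschitz, and let $G=\sum_i\zeta(x_i)$. Choose $\psi'$ proportional to $(1+s(G-\langle G\rangle_\psi))\psi$. By the eigenvalue equation, the left side of \eqref{eq.second} is at most $\frac12s^2\int|\nabla\zeta|^2\rho$. Also $\rho_{\psi'}=\rho+2s\Cov(\hat\rho,G)+O(s^2)$ in $L^1$. Let $\Phi=w\star S((1+\chi^2)\hat\rho)$. Sending $s$ to zero and using \eqref{eq.hardy}, we obtain
\begin{equation}\label{eq.cov}
\|\Cov(\Phi(\cdot),G)\|_{L^6(A_t)}^2\le\frac Ct\int|\nabla\zeta|^2\rho .
\end{equation}

Let $\mathcal C(x,y)=\Cov\bigl(\Phi(x),S(\eta^2\hat\rho)(y)\bigr)$, so that $X=\frac12\int_{A_{3t}}\mathcal C(x,x)\,dx$. Cover $A_{3t}$ by balls $B_n=B(y_n,\ell_n)$, with $y_n\in A_{3t}$ and $\ell_n=\ell(y_n)$, such that the balls $3B_n$ have bounded overlap. Put $N_n=\int_{3B_n\cap A_{4t}}\rho$. For $y\in B_n$ and $|\alpha|\le4$, apply \eqref{eq.cov} with $\zeta(x)=\eta^2(x)\partial_y^\alpha\sigma_x(y)$. This gives
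\[
\|\partial_y^\alpha\mathcal C(\cdot,y)\|_{L^6(A_t)}\le Ct^{-1/2}\ell_n^{-4-|\alpha|}N_n^{1/2}.
\]
For $x\in B_n$, the Sobolev embedding in the variable $y$ gives
\[
|\mathcal C(x,x)|\le C\sum_{|\alpha|\le4}\ell_n^{|\alpha|-3}\int_{B_n}|\partial_y^\alpha\mathcal C(x,y)|\,dy .
\]
By H\"older's inequality in $x$, it follows that $\int_{B_n}|\mathcal C(x,x)|\,dx\le Ct^{-1/2}\ell_n^{-3/2}N_n^{1/2}$. We sum over $n$ with the Cauchy-Schwarz inequality and use Lemma~\ref{lem.basic}(a):
\[
|X|\le Ct^{-1/2}\Bigl(\int_{A_t}\frac d{\ell^6}\Bigr)^{1/2}\Bigl(\int_{A_{4t}}\frac\rho d\Bigr)^{1/2}\le Ct^{-2}(t^{-7}+P_t)^{1/2}.
\]
The last expression is at most $Ct^{3/2}(t^{-7}+P_t)\le C\cR$.
\end{proof}

\section{Screened potential estimates}\label{sec.screened}

Throughout this section $K=1$, $R_1=0$ and $z_1=z$. The following bound is the main input for Section~\ref{sec.proof}.

\begin{lemma}[Screened potential estimate]\label{lem.potential}
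There are $\lambda,C>0$ such that, for all $z>0$, all $0<t\le1$ and all states,
\[
\lambda P_t(\omega)\le\F(\omega)-F+Ce(t).
\]
\end{lemma}

For $t\le Cz^{-1/3}$ this follows from Lemma~\ref{lem.initial}. To move outwards, we compare $u_\omega$ with a solution of the linearized TF equation. The argument is modelled on harmonic approximation in elliptic regularity theory.

\begin{lemma}[Iterative step]\label{lem.iterative}
There is a universal constant $C_1$ with the following property. For each $L\ge8$ there are $c_L,C_L>0$, and for each $t\le1/10$ a cutoff at scale $t$ with $\Lambda=C_L$, such that
\[
P_{Lt}(\omega)\le C_1L^{-8}P_t(\omega)+C_L\bigl(\F(\omega)-F+|X(\omega)|+\cR_t(\omega)\bigr)
\]
whenever $z^{1/3}t\ge C_L$ and $t^7P_t(\omega)\le c_L$.
\end{lemma}

\begin{proof}
In this proof $C$ does not depend on $L$. Write $u=u_\omega$, $f=f_\omega$, $P=P_t(\omega)$ and $\epsilon_0=L^{-8}$.

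Let $u_0$ minimize $\int_{A_{4t}}(|\nabla u_0|^2+18|x|^{-2}u_0^2)$ subject to $u_0=u$ on $|x|=4t$. Then $\Delta u_0=18|x|^{-2}u_0$, and the minimum is at most $CP$ by \eqref{eq.hardy}. The component of $u_0$ with angular momentum $l$ is homogeneous of degree $-p_l$, where $2p_l-1=(72+(2l+1)^2)^{1/2}>8$. Hence
\begin{equation}\label{eq.decay}
\int_{A_s}\bigl(|\nabla u_0|^2+|x|^{-2}u_0^2\bigr)\le C(t/s)^8P\qquad(s\ge4t).
\end{equation}
Interior estimates now give $|\partial^\alpha u_0|\le C_L(t^7P)^{1/2}|x|^{-4-|\alpha|}$ for $|x|\ge(4+\epsilon_0)t$ and $|\alpha|\le3$.

Let $\vartheta\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. With $y=(|x|-4t)/(\epsilon_0t)$, define
\[
v=-\vartheta(y)u_0,\qquad n=\vartheta(y-1)^2\Bigl(1-\frac{4t}{|x|}\Bigr),\qquad m=\eta^2=\epsilon_0n .
\]
This gives a cutoff at scale $t$ which does not depend on the state. If $c_L$ is small, then $v$ satisfies \eqref{eq.v}. Also $\int|\nabla v|^2\le C_LP$, so Lemma~\ref{lem.replace} applies.

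Put $\tilde u=u-u_0$. On the support of $n$ we have $v=-u_0$. By \eqref{eq.TF3} and the mean value theorem, $|4\pi q+18|x|^{-2}u_0|\le\epsilon_0|x|^{-2}|u_0|$ there, provided $z^{1/3}t$ is large and $c_L$ is small. Thus, on the support of $n$,
\[
u+v=\tilde u,\qquad|4\pi(f-q)+\Delta\tilde u|\le\epsilon_0|x|^{-2}|u_0| .
\]
Integration by parts and \eqref{eq.hardy} give
\[
4\pi\int n(u+v)(f-q)\ge\int n|\nabla\tilde u|^2-\frac12\int\tilde u^2\Delta n-C\epsilon_0P .
\]
The function $\Delta n$ is supported in the layer $4t\le|x|\le(4+3\epsilon_0)t$, and $|\Delta n|\le C/(\epsilon_0t^2)$. Since $\tilde u=0$ on $|x|=4t$, the integral of $\tilde u^2$ over this layer is at most $C\epsilon_0^2t^2P$. So the middle term is $O(\epsilon_0P)$.

Next, $n+|x||\nabla n|\le C$. By \eqref{eq.hardy} and \eqref{eq.mult}, $D(m(f-q))\le C\epsilon_0^2P$. Since $\G(\omega)\ge F$ by Lemma~\ref{lem.glue}, and $n\ge1/2$ on $A_{8t}$, Lemma~\ref{lem.replace} yields
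\[
\frac{\epsilon_0}{8\pi}\int_{A_{8t}}|\nabla\tilde u|^2\le C\epsilon_0^2P+\F(\omega)-F+|X|+C_L\cR .
\]
We divide by $\epsilon_0$ and combine the result with \eqref{eq.decay} for $s=Lt$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.potential}]
Fix $L\ge\max\{8,12C_1\}$. From now on constants may depend on $L$. By Lemma~\ref{lem.initial} and \eqref{eq.smear}, we can choose $0<\lambda\le1/(4C_L)$ such that
\begin{equation}\label{eq.start}
2\lambda P_t(\omega)\le\F(\omega)-F+Ce(t)\qquad\text{for }t\le\min\{t_0,1\},
\end{equation}
where $t_0=C_Lz^{-1/3}$. Put $t_k=L^kt_0$, $\lambda_0=2\lambda$ and $\lambda_{k+1}=\lambda_k-t_k^{\kappa/2}$. We shall choose first a large $C_*$ and then a small $t_*$, both independent of $z$, such that
\begin{equation}\label{eq.ind}
\lambda_kP_{t_k}(\omega)\le\F(\omega)-F+C_*e(t_k)\qquad\text{for all }\omega,\text{ whenever }t_k\le t_* .
\end{equation}
For small $t_*$ we have $\lambda_k\ge\lambda$ in this range. Since $P_t$ is nonincreasing in $t$, the lemma follows from \eqref{eq.start} and \eqref{eq.ind}.

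The case $k=0$ is \eqref{eq.start}. Assume \eqref{eq.ind} for $t=t_k$. Let $\omega_0$ be a state for which
\[
a=\lambda_{k+1}P_{Lt}(\omega_0)-(\F(\omega_0)-F)
\]
is positive. We have to show that $a\le C_*e(Lt)$.

Apply Lemma~\ref{lem.select} with the cutoff of Lemma~\ref{lem.iterative}. We obtain a state $\omega$ with $|X|\le C\cR$ and
\[
a+\F(\omega)-F\le Y\coloneqq\lambda_{k+1}P_{Lt}(\omega)+C\cR_t(\omega).
\]
By the induction hypothesis,
\begin{equation}\label{eq.Y}
\lambda_kP_t(\omega)\le Y+C_*e(t).
\end{equation}
As $P_{Lt}\le P_t$, this implies $(t^{\kappa/2}-Ct^\kappa)P_t\le(C_*+C)e(t)$. Hence $t^7P_t\le c_L$ if $t_*$ is small, and Lemma~\ref{lem.iterative} applies to $\omega$. Because $\F(\omega)-F\le Y$ and $C_L\lambda_{k+1}\le1/2$, it gives $P_{Lt}\le2C_1L^{-8}P_t+C\cR$. For small $t_*$ we conclude, using \eqref{eq.Y}, that
\[
Y\le3C_1L^{-8}\lambda_kP_t+Ce(t)\le\tfrac14L^{-7}\bigl(Y+C_*e(t)\bigr)+Ce(t).
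\]
The last constant does not depend on $C_*$. For large $C_*$ we get $a\le Y\le L^{-7}C_*e(t)\le C_*e(Lt)$.
\end{proof}

\section{Proof of Theorem~\ref{thm.main}}\label{sec.proof}

We return to general $K$. Let $0<\epsilon_1<1$ be a small constant, which will be fixed in the proof of Proposition~\ref{prop.main}. Choose $M\ge8$ and a smooth function $\alpha\colon[0,\infty)\to[0,\pi/2]$ with $\alpha=0$ on $[0,4]$, $\alpha=\pi/2$ on $[M,\infty)$ and $s|\alpha'(s)|\le\epsilon_1$. Put $r=Mt$ and
\begin{gather*}
\chi_j=\cos\alpha(|x-R_j|/t),\qquad\eta_j=\sin\alpha(|x-R_j|/t),\\
\chi=\sum_j\chi_j,\qquad\eta=\prod_j\eta_j .
\end{gather*}
Constants may now depend on $\epsilon_1$ and $M$, except those denoted by $C_K$. We assume $t\le c_*\min\{1,R\}$, where $c_*$ is a small constant chosen last. In particular $100r\le\min\{R,\tau\}$.

The objects $\G$, $\rho^\sea$ and $\xi$ are formed with the cutoff $(\chi,\eta)$ and with $v=0$. Likewise $F_j$, $\G_j$ and $\xi_j$ refer to the $j$-th atom with the cutoff $(\chi_j,\eta_j)$. Set
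\begin{gather*}
F_*=E_V^\TF+\sum_j(F_j-E_{V_j}^\TF),\\
\delta=\max_j\sup_{B(R_j,4r)}(\phi-\phi_j),\qquad\cQ=e(t)+t\delta^2 .
\end{gather*}
By \eqref{eq.TF2}, $0\le\delta\le CR^{-4}$. The theorem will follow from the next statement.

\begin{proposition}\label{prop.main}
We have $|F-F_*|\le C\cQ$ and $0\le E_V(Z)-F\le C\cQ$.
\end{proposition}

We describe the $j$-th core of a state by its excess energy and its excess charge,
\[
\K_j(\omega)=\G_j(\omega)-F_j+e(t)\ge e(t),\qquad a_j=\chi_j^2(\rho-\rho_j^\TF).
\]
Both depend only on $\omega_{\chi_j}$. In (Q) we also use the observables
\[
\hat a_j(\zeta)=\int\zeta\chi_j^2(\hat\rho-\rho_j^\TF).
\]
For $0<s\le t$, a \emph{test function at scale $s$} is a real $\zeta\in C_c^1(B(R_j,3Ms))$ which is harmonic in $B(R_j,4s)$ and satisfies $|\Delta\zeta|\le s^{-2}$. Such a function obeys $|\zeta|+s|\nabla\zeta|\le C$.

\begin{lemma}\label{lem.core}
Let $\omega$ be a state and $\zeta$ a test function at scale $s$. Then
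\begin{gather}
\|a_j\|_t^2\le2\lambda^{-1}\K_j+Ce(t),\label{eq.core1}\\
\int_{4s<|x-R_j|<3Ms}\chi_j^2\rho\le Cs^4(s^{-7}+\K_j),\label{eq.core2}\\
\Bigl|\int\zeta a_j\Bigr|^2\le Cs(\K_j+e(s)).\label{eq.core3}
\end{gather}
In \textup{(Q)}, if in addition $\zeta$ is constant on $B(R_j,4s)$, then
\begin{equation}\label{eq.core4}
\langle\hat a_j(\zeta)^2\rangle_\omega\le Cs(\K_j+e(s)).
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem.glue}, for the $j$-th atom, gives a state with density $\rho_j^\TF+a_j+\xi_j\ge\chi_j^2\rho$. By Lemma~\ref{lem.potential}, this state satisfies $\lambda P_s\le\K_j+Ce(s)$. The atomic and molecular smearings agree on the support of $\chi_j$, and $D(\xi_j)\le Ce(t)$. This proves \eqref{eq.core1}. The bounds \eqref{eq.core2} and \eqref{eq.core3} follow from parts (a) and (c) of Lemma~\ref{lem.basic}, together with $|\int\zeta\xi_j|^2\le CsD(\xi_j)$.

For \eqref{eq.core4} we may assume that $\omega$ is a wave function $\psi$. Let $G=\hat a_j(\zeta)$. Take a real $\vartheta\in C_c^\infty(-1,1)$ with $\int\vartheta^2=1$, and put $\psi_y=\vartheta(G-y)\psi$ for $y\in\R$. Let $\K_j[\cdot]$ be the quadratic form that agrees with $\K_j$ on normalized functions. The IMS formula and \eqref{eq.core2} give
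\[
\int\K_j[\psi_y]\,dy\le\K_j[\psi]+C\int\chi_j^2|\nabla(\zeta\chi_j^2)|^2\rho\le C(\K_j[\psi]+e(s)).
\]
On the support of $\psi_y$ the observable $G$ varies by at most $2$. So \eqref{eq.core3}, applied to $\psi_y/\|\psi_y\|$, gives
\[
\|G\psi_y\|^2\le4\|\psi_y\|^2+Cs\bigl(\K_j[\psi_y]+e(s)\|\psi_y\|^2\bigr).
\]
We integrate over $y$ and use $se(s)\ge1$.
\end{proof}

For $i\ne j$, the interaction of two cores in (Q) and (HF) is
\[
\W_{ij}=2D(a_i,a_j)+\iint\chi_i^2(x)\chi_j^2(y)\frac{\rho^{(2)}(x,y)-\rho(x)\rho(y)}{|x-y|}\,dx\,dy .
\]
In (KS) the second term is omitted. In (Q) it contains the van der Waals attraction, and in (HF) it is the exchange term singled out in \cite{Goto}.

\begin{lemma}[Interaction of cores]\label{lem.vdw}
Every state satisfies
\[
|D(a_i,a_j)|\le C\frac tR(\K_i+\K_j),\qquad|\W_{ij}|\le C\frac tR(\K_i+\K_j+\cR).
\]
\end{lemma}

\begin{proof}
Fix a smooth $\zeta\colon[0,\infty)\to[0,1]$, equal to $1$ on $[0,M]$ and supported in $[0,2M)$. Let $s_k=2^{-k}t$ and $\zeta_{j,k}=\zeta(|x-R_j|/s_k)$. We drop the index $j$ when it is clear. For $x\in B(R_i,r)$ and $x'\in B(R_j,r)$, Poisson's formula gives
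\begin{equation}\label{eq.poisson}
\frac1{|x-x'|}=\iint\frac{h_y(x)h_{y'}(x')}{|y-y'|}\,dy\,dy' .
\end{equation}
Here $dy$ and $dy'$ are the normalized surface measures on $\partial B(R_i,4r)$ and $\partial B(R_j,4r)$, and $|y-y'|\ge R/2$. The Poisson kernels $h_y$ and $h_{y'}$ are harmonic and bounded by $C$ on the concentric balls of radius $3r$. For such a function $h$, the product $\zeta_0h$ is a bounded multiple of a test function at scale $t$. The first assertion thus follows from \eqref{eq.core3}. This also settles (KS).

\emph{Model} (Q). Here $\W_{ij}$ is the integral of $|y-y'|^{-1}\langle\hat a_i(h_y)\hat a_j(h_{y'})\rangle_\omega$, by \eqref{eq.poisson}. It suffices to show, for $h$ and $h'$ as above, that
\begin{equation}\label{eq.tensor}
|\langle\hat a_i(h)\hat a_j(h')\rangle_\omega|\le Ct(\K_i+\K_j).
\end{equation}
Localizing $\omega$ with $\zeta_{i,0}+\zeta_{j,0}$ changes neither side. Moreover, the quantities involved are affine in $\omega$, and they do not couple different values of the particle numbers $n_i,n_j$ in the balls $B_i=B(R_i,2r)$ and $B_j=B(R_j,2r)$. So we may assume that $\omega$ is an $H_0^1$ function
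\[
\psi\in\textstyle\bigwedge^{n_i}L^2(B_i;\mathbb C^2)\otimes\bigwedge^{n_j}L^2(B_j;\mathbb C^2).
\]
On smooth compactly supported functions in the second factor, $\K_j[\cdot]$ is the form of a symmetric operator. Let $\mathsf K_j\ge e(t)$ be its Friedrichs extension, and define $\mathsf K_i$ in the same way. The operators $\hat a_j(\cdot)$ are bounded at fixed $n_j$, so \eqref{eq.core3} and \eqref{eq.core4} extend to the form domain of $\mathsf K_j$.

Put $e_k=e(s_k)=2^{(7-\theta)k}e(t)$, and let $\Pi_k$ be the spectral projection of $\mathsf K_j$ for $[0,e_{k+1})$. Let $0\le k\le n$. With $\tilde h=h'-h'(R_j)$, decompose
\[
\zeta_0h'=h'(R_j)\zeta_0+\sum_{l=0}^{n-1}(\zeta_l-\zeta_{l+1})\tilde h+\zeta_n\tilde h .
\]
We have $|\tilde h|\le C|x-R_j|/t$ and $|\nabla\tilde h|\le C/t$ on $B_j$. So the $l$-th term of the sum is $C2^{-l}$ times a test function at scale $s_l$ which vanishes on $B(R_j,4s_l)$. The last term is $C2^{-n}$ times a test function at scale $s_n$. We apply \eqref{eq.core3} to the last term and \eqref{eq.core4} to the others:
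\begin{gather*}
\|\hat a_j(\zeta_0)\Pi_k\|^2\le Cte_k,\qquad\|\Pi_n\hat a_j(\zeta_n\tilde h)\Pi_n\|^2\le Ct8^{-n}e_n,\\
\|\hat a_j((\zeta_l-\zeta_{l+1})\tilde h)\Pi_k\|^2\le Ct8^{-l}(e_k+e_l).
\end{gather*}
The sequence $8^{-l}e_l$ grows geometrically. Therefore
\[
\|\Pi_n\hat a_j(h')\Pi_k\|^2\le Ct(e_k+8^{-n}e_n),
\]
and the same bound holds for the core $i$.

Let $\Theta_k$ be the spectral projection of $\mathsf K_i+\mathsf K_j$ for $[e_k,e_{k+1})$. Then $\sum_{k\ge0}\Theta_k=1$, and $\Theta_k$ is dominated by the tensor product of the two projections $\Pi_k$. For $k\le n$ it follows that
\[
\|\Theta_n\,\hat a_i(h)\otimes\hat a_j(h')\,\Theta_k\|\le Ct(e_k+8^{-n}e_n)\le Ct\,(e_ke_n)^{1/2}\,2^{-(\theta-1)(n-k)/2}.
\]
The case $k>n$ follows by taking adjoints. Since $\theta=11/10>1$, the Schur test bounds the left side of \eqref{eq.tensor} by $Ct\sum_ke_k\|\Theta_k\psi\|^2\le Ct(\K_i+\K_j)$.

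\emph{Model} (HF). The exchange term has modulus at most $CR^{-1}\|\chi_i\gamma\chi_j\|_{\mathrm{HS}}^2$. Diagonalize $\tilde\gamma=\zeta_{j,0}\gamma\zeta_{j,0}=\sum_kn_k|\psi_k\rangle\langle\psi_k|$ and put $c_k=\langle\psi_k,\chi_j^2\psi_k\rangle$. Since $\gamma^2\le\gamma$ and $\chi_i^2\le1-\zeta_{j,0}^2$,
\[
\|\chi_i\gamma\chi_j\|_{\mathrm{HS}}^2\le\tr\chi_j^2(\tilde\gamma-\tilde\gamma^2)\le\sum_kn_k(1-n_k)c_k^2+\sum_kn_k(1-c_k).
\]
The last sum equals $\int\zeta_{j,0}^2\eta_j^2\rho$, which is at most $Ct\cR$ by Lemma~\ref{lem.basic}(a).

The quasi-free state of $\tilde\gamma$ is the average of random Slater determinants in which the $\psi_k$ are occupied independently with probabilities $n_k$. The mean of $\K_j$ over these determinants is $\K_j(\omega)$, and the first sum is the variance of $\int a_j$. Applying \eqref{eq.core3} to each determinant bounds this sum by $Ct\K_j(\omega)$.
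\end{proof}

We can now express $\G$ through the atomic quantities.

\begin{lemma}\label{lem.algebra}
Every state satisfies
\[
\Bigl|\G(\omega)-F_*-\sum_j\K_j-\sum_{i<j}\W_{ij}\Bigr|\le\frac14\sum_j\K_j+C\cQ .
\]
\end{lemma}

\begin{proof}
Let $\mathcal B=\tr T\chi\gamma\chi+I(\omega_\chi)-D(\chi^2\rho)+\mu(\int\chi^2\rho-Z)$. By \eqref{eq.TF1}, \eqref{eq.seaup} and $\int\rho^\sea\le Ct^{-3}$,
\begin{equation}\label{eq.G}
\G=E_V^\TF+\mathcal B+\int\chi^2\bigl(p(\phi)-\phi\rho\bigr)+D(\rho^\sharp-\rho^\TF)+O(e(t)).
\end{equation}
The same formula holds for each atom. The supports of the $\chi_j$ are disjoint, so $\mathcal B-\sum_j\mathcal B_j=\sum_{i<j}(\W_{ij}-2D(a_i,a_j))$. With $b=\sum_j\chi_j^2(\rho^\TF-\rho_j^\TF)$ we have
\begin{equation}\label{eq.density}
\rho^\sharp-\rho^\TF=\sum_ja_j+\xi-b,\qquad\rho_j^\sharp-\rho_j^\TF=a_j+\xi_j .
\end{equation}
We subtract the atomic versions of \eqref{eq.G} from the molecular one. Up to $O(e(t))$, the expression to be estimated then equals
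\begin{multline}\label{eq.rest}
\sum_j\int h_ja_j+D(\xi-b)-\sum_jD(\xi_j)\\
+\sum_j\int\chi_j^2\bigl[p(\phi)-p(\phi_j)-p'(\phi_j)(\phi-\phi_j)\bigr],
\end{multline}
where $h_j=\phi_j-\phi+w\star(\xi-\xi_j-b)$.

Since $p''(\phi)\le Cd^{-2}$, we have $0\le\rho^\TF-\rho_j^\TF\le C\delta d^{-2}$ on $B(R_j,4r)$. Hence $D(b)$ and the last sum in \eqref{eq.rest} are $O(t\delta^2)$. So all terms of \eqref{eq.rest} except the first are $O(\cQ)$.

On $B(R_j,4r)$,
\[
-\Delta h_j=4\pi\bigl(\eta_j^2(\rho^\TF-\rho_j^\TF)+\xi-\xi_j\bigr).
\]
This vanishes on $B(R_j,4t)$, and it is bounded by $C(\delta+\tau^{-4})t^{-2}$. Also $|h_j|\le C(\delta+\tau^{-4})$ for $r\le|x-R_j|\le4r$. We cut $h_j$ off between the radii $2r$ and $3r$. By the interior gradient estimate, the result is $C(\delta+\tau^{-4})$ times a test function at scale $t$. Now \eqref{eq.core3} gives
\[
\Bigl|\int h_ja_j\Bigr|\le C(\delta+\tau^{-4})(t\K_j)^{1/2}\le\frac14\K_j+C\cQ .\qedhere
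\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.main}]
\emph{Lower bound.} Lemma~\ref{lem.select}, with $\lambda=0$, provides a state $\omega$ with $\F(\omega)\le F+C\cR$ and $|X|\le C\cR$. Write $u=u_\omega$, $f=f_\omega$ and $m=\eta^2$. Since $d|\nabla m|\le\epsilon_1$, integration by parts, \eqref{eq.hardy} and \eqref{eq.mult} give
\[
\int muf\ge\frac1{4\pi}\int m|\nabla u|^2-C_K\epsilon_1P_t\ge2D(mf)-C_K\epsilon_1P_t .
\]
Put $Y=D(mf)+\sum_j\K_j(\omega)$. For small $c_*$, Lemmas~\ref{lem.replace}, \ref{lem.vdw} and~\ref{lem.algebra} imply
\[
F\ge F_*+\tfrac12Y-(C_K\epsilon_1+Ct^\kappa)P_t-C\cQ .
\]
On the other hand, $\rho-\rho^\TF=m(\rho-\rho^\TF)+\sum_ja_j-b$. By Lemma~\ref{lem.basic}(b), \eqref{eq.smear} and \eqref{eq.core1},
\[
P_t\le C_KY+Ct^{4/3}P_t+C\cQ .
\]
We choose first $\epsilon_1$ and then $c_*$ small, in such a way that the choice also serves for $K=1$. This gives
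\begin{equation}\label{eq.lower}
F\ge F_*+\frac14\sum_j\K_j(\omega)-C\cQ .
\end{equation}

\emph{Upper bound.} For a single atom $F=F_*$ and $\delta=0$. So \eqref{eq.lower} yields, for each $j$, a state $\omega_j$ with $\K_j(\omega_j)\le Ce(t)$. Localize $\omega_j$ to $B(R_j,2r)$ with a smooth function equal to $1$ on $B(R_j,r)$. From now on let $\omega$ be the antisymmetrized product of these $K$ states; in (HF) and (KS) it is the sum of their density matrices. Then $\K_j(\omega)=\K_j(\omega_j)$ and $\W_{ij}=2D(a_i,a_j)$. By Lemmas~\ref{lem.glue}, \ref{lem.vdw} and~\ref{lem.algebra},
\[
F\le\F(\omega^\sharp)\le\G(\omega)\le F_*+C\cQ .
\]
This proves the first assertion. It also shows that $\F(\omega^\sharp)\le F+C\cQ$.

\emph{Neutrality.} If $\max_jz_j\le\tau^{-3}$, then $E_V(Z)-F\le-F\le C\tau^{-7}$ by \eqref{eq.crude}, and we are done.

Otherwise, \eqref{eq.TF2} shows that $\rho^\TF\ge c\tau^{-6}$ on a ball of radius $4K\tau$. At least half of this ball lies in $A_{2\tau}$, where $\xi=-\rho^\TF$. Put $\Sigma=te(t)=t^{2\kappa}\tau^{-6}$. By \eqref{eq.xi}, \eqref{eq.core3}, \eqref{eq.density} and $0\le\int b\le Ct\delta$, we obtain for small $c_*$
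\[
-Ct^{-3}\le\int\rho^\sharp-Z\le C\Sigma^{1/2}+Ct^{-21/10}-c\tau^{-3}\le-\frac c2\tau^{-3}.
\]
In (HF) and (KS), $\omega^\sharp$ is therefore admissible for $E_V(Z)$, and $E_V(Z)\le\F(\omega^\sharp)+Ct^{-3}\le F+C\cQ$.

In (Q), the particle number of $\omega^\sharp$ has variance at most $C\Sigma$, by Lemma~\ref{lem.glue}, \eqref{eq.core2} and \eqref{eq.core4}. By Chebyshev's inequality, the sectors with $Z-Ct^{-3}\le N\le Z$ carry at least half of the weight of $\omega^\sharp$. Since $\F\ge F$ in every sector, one of these sectors contains a state with $\F\le F+C\cQ$. Again $E_V(Z)\le F+C\cQ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Proposition~\ref{prop.main}, applied to the molecule and to each atom, gives
\[
|D(\uZ,\uR)-D^\TF(\uZ,\uR)|\le C(t^{-7+\theta}+t\delta^2).
\]
Since $\delta\le CR^{-4}$, the choice $t=c_*\min\{1,R\}^{8/(8-\theta)}$ proves \eqref{eq.main}.

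For \eqref{eq.limit}, take $t=c_*R^{15/(15-\theta)}$. On $B(R_j,R/2)$ the function $u=\phi-\phi_j$ satisfies $0\le u\le CR^{-4}$ and $\Delta u\ge4\pi p''(\phi_j)u$. Its spherical mean $\bar u(s)$ is therefore nondecreasing. If $z_{\min}$ is large, \eqref{eq.TF3} gives $(s^2\bar u')'\ge\frac{63}4\bar u$ on $[t,R/2]$.

The function $y(s)=s^{7/2}+\frac79t^8s^{-9/2}$ solves $(s^2y')'=\frac{63}4y$ with $y'(t)=0$. Hence $s^2(\bar u'y-\bar uy')\ge0$, so $\bar u/y$ is nondecreasing. Since $u$ is nonnegative and subharmonic,
\[
\sup_{B(R_j,4r)}u\le C\bar u(8r)\le CR^{-4}(t/R)^{7/2}.
\]
Thus $\cQ\le C(t^{-7+\theta}+t^8R^{-15})\le CR^{-7+\epsilon'}$. As $D^\TF\to\Gamma(\uR)$, this proves \eqref{eq.limit}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.main}]
Let $\hat D=F+U-\sum_jF_j$. Proposition~\ref{prop.main} for atoms, with $t=c_*$, gives $D\ge\hat D-C$. For molecules it gives
\begin{equation}\label{eq.hat}
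|\hat D-D^\TF|\le C\min\{1,R\}^{-7+\epsilon}.
\end{equation}
We prove $\hat D\ge c/R-C$ by induction on $K$. For $K=1$ we have $\hat D=0$. By \eqref{eq.hat} and $D^\TF\ge0$, only small $R$ need be considered. Label the nuclei so that $|R_1-R_2|=R$ and $z_1\le z_2$.

As an infimum of affine functions, $F$ is concave in $\uZ$. Let $F_{\rm at}(s)\le0$ be its value for an atom of charge $s$. By concavity and \eqref{eq.crude},
\[
F_{\rm at}(z_1+z_2)-F_{\rm at}(z_2)\ge\frac{z_1}{z_2}\bigl(F_{\rm at}(2z_2)-F_{\rm at}(z_2)\bigr)\ge-Cz_1z_2^{4/3}.
\]

\emph{Case 1: $z_2\le c_1R^{-3}$, with $c_1$ small.} Consider the two systems of $K-1$ nuclei obtained by placing the whole charge $z_1+z_2$ at $R_1$ or at $R_2$. The pair $(V,U-z_1z_2/R)$ is a convex combination of their pairs $(V,U)$. Concavity and the induction hypothesis give
\[
\hat D\ge\frac{z_1z_2}R-Cz_1z_2^{4/3}-C\ge\frac{z_1z_2}{2R}-C .
\]

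\emph{Case 2: $z_2\ge c_1R^{-3}$.} Let $G(s)$ be the value of $F+U$ with charge $s$ at $R_1$, minus its value with no charge there. Define $G^\TF(s)$ in the same way. Then $G$ is concave and $G(0)=0$. By the induction hypothesis, it suffices to prove
\begin{equation}\label{eq.goal}
G(z_1)-F_{\rm at}(z_1)\ge cR^{-4}.
\end{equation}

Let $\rho^0$ and $\phi^0$ be the TF density and potential without the first nucleus. By \eqref{eq.TF2}, $c_2R^{-4}\le\phi^0\le CR^{-4}$ on $B(R_1,R/2)$, for some $c_2>0$. Every charge distribution $\nu$ of finite Coulomb energy satisfies $E_V^\TF\ge-\int p(V-w\star\nu)-D(\nu)$. We take for $\nu$ the sum of $\rho^0$ and a uniform charge $s$ on $\partial B(R_1,a)$, with $a\le R/2$. This yields
\[
G^\TF(s)\ge c_2sR^{-4}-\frac{s^2}{2a}-C\bigl(sa^2R^{-6}+s^{5/2}a^{1/2}\bigr).
\]
Choose $s_*=c_3R^{-3}$ and $a=c_3^{1/3}R$, with $c_3$ small. Then $G^\TF(s_*)\ge\frac12c_2s_*R^{-4}$. For small $R$ we also have $s_*\ge1$ and $|F_{\rm at}(s_*)|\le Cs_*^{7/3}\le\frac18c_2s_*R^{-4}$.

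Now apply \eqref{eq.hat} with and without the first nucleus. Since $D^\TF$ is nondecreasing in each charge and atomic TF energies are negative, we get for small $R$
\[
G(s)-F_{\rm at}(s)\ge G^\TF(s_*)-CR^{-7+\epsilon}\ge\tfrac14c_2s_*R^{-4}\qquad(s\ge s_*).
\]
This proves \eqref{eq.goal} if $z_1\ge s_*$. If $1\le z_1\le s_*$, concavity gives $G(z_1)\ge z_1G(s_*)/s_*\ge\frac18c_2R^{-4}$, and \eqref{eq.goal} follows again.

Finally, moving the atoms far apart shows that $\inf_{\uR}D(\uZ,\uR)\le0$. Hence every minimizing configuration has $D(\uZ,\uR)\le0$, and so $R\ge c/C$.
\end{proof}

\end{document}
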